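\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\oX}{\overline{X}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\title{Counting problems on non-amenable covers of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-trivial normal subgroup of the fundamental group of a closed manifold of variable negative curvature, and let $\delta$ be its critical exponent. When the deck group is non-elementary hyperbolic, we prove that the orbital function of $\Gamma$ is asymptotic to $Ce^{\delta\rho}\rho^{-3/2}$, and we count the closed geodesics which lift to the cover. The same order of growth is an upper bound for every non-amenable deck group. Both results use a theorem valid for all deck groups: $e^{-\delta\rho}N_\Gamma(x,x,\rho)$ is asymptotic to a non-increasing log-convex function.
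\end{abstract}

\maketitle

\section{Introduction}

\textbf{Historical background.} Let $\Gamma$ be a discrete group of isometries of a simply connected manifold $X$ of pinched negative curvature. The counting problem asks for the growth of the \textbf{orbital function}
$$N_\Gamma(x,y,\rho):=\sharp\{\gamma\in\Gamma\ :\ d(x,\gamma y)\le\rho\},$$
whose exponential rate $\delta$ is the critical exponent of $\Gamma$. Completing a line of work which goes back to Huber and Margulis, Roblin \cite{Ro1} proved that $N_\Gamma\sim Ce^{\delta\rho}$ when the Bowen--Margulis--Sullivan measure is finite and mixing. When this measure is infinite one has $N_\Gamma=o(e^{\delta\rho})$, and the problem is to find the missing factor.

Infinite regular covers of closed manifolds form the basic family of examples. For Abelian deck groups of rank $d$, the factor $\rho^{-d/2}$ appears in the work of Epstein \cite{Ep} and of Pollicott and Sharp \cite{PS}. Boulanger \cite{Bo1} approached nilpotent covers and degenerate Kleinian groups by comparing $N_\Gamma$ with the heat kernel of $\mathbb H^3/\Gamma$. His sharp estimates assume that the normalised orbital function $f$ is \textbf{roughly decreasing}, meaning that $f(\rho')\le Cf(\rho)$ for $\rho'\ge\rho\ge\rho_0$. He pointed out that he knew no way of checking this without first solving the counting problem. In constant curvature, spectral theory has since made the assumption unnecessary for these groups \cite{Bo2}; see \cite{BM,Ka} for further spectral results. These arguments need averages over spheres to be functions of the Laplacian, which fails in variable curvature.

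Much less is known when the deck group is not amenable. The critical exponent is then smaller than that of the base \cite{Br,DS}, and it follows that the Poincar\'e series converges at $\delta$ \cite{MYJ}. To our knowledge the missing factor has not been determined for any such cover of a manifold of variable curvature. A guess is provided by random walks.

\begin{theorem}[Gou\"ezel \cite{Go}]
Let $p$ be a symmetric, aperiodic probability measure whose support is a finite generating set of a non-elementary hyperbolic group. Then $p^{*n}(g)\sim C(g)R^{-n}n^{-3/2}$ for some $R>1$ and $C(g)>0$.
\end{theorem}

Surface groups had been treated by Gou\"ezel and Lalley \cite{GL}, and Ledrappier and Lim \cite{LL} proved the analogue for the heat kernel of the universal cover of a closed negatively curved manifold. In all three proofs, the final Tauberian step rests on the spectral theorem for a self-adjoint operator. Orbit counting in variable curvature comes with no such operator.

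\medskip
\textbf{The strategy and the setting.} Throughout, $M=X/\Gamma_0$ is a closed manifold of dimension at least $2$ and negative curvature, scaled so that the curvature is at most $-1$. The group $\Gamma$ is a non-trivial normal subgroup of $\Gamma_0$ with critical exponent $\delta$, and $G=\Gamma_0/\Gamma$ is the \textbf{deck group}.

We keep the stochastic viewpoint of \cite{Bo1}, but the random object is the geodesic itself. We choose an orbit point at random and reveal its direction one scale at a time, which produces martingales. The role of self-adjointness is played by the fact that a geodesic loop can be run backwards.

\medskip
\textbf{Description of the results.} Our main theorem solves the counting problem for hyperbolic deck groups. We fix $o\in X$ and denote Dirac masses by $\DD$.

\begin{theorem}\label{main}
Assume that $G$ is non-elementary and Gromov hyperbolic. For all $x,y\in X$ there is $C(x,y)>0$ such that
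$$N_\Gamma(x,y,\rho)\underset{\rho\to\infty}{\sim}C(x,y)\,\frac{e^{\delta\rho}}{\rho^{3/2}}.$$
Moreover there are $c_0>0$, a probability measure $\nu$ on $\partial G$, and $\delta$-conformal probability measures $(\mu_\xi)_{\xi\in\partial G}$ for $\Gamma$ on $\partial X$, such that, weakly,
$$\rho^{3/2}e^{-\delta\rho}\sum_{\gamma\in\Gamma,\ d(o,\gamma o)\le\rho}\DD_{\gamma o}\otimes\DD_{\gamma^{-1}o}\ \longrightarrow\ c_0\int_{\partial G}\mu_\xi\otimes\mu_\xi\,d\nu(\xi).$$
\end{theorem}

\begin{corollary}\label{closed}
Under the same assumption, the number of oriented primitive closed geodesics of $M$ of length at most $L$ which lift to closed curves in $X/\Gamma$ is asymptotic to $Ce^{\delta L}L^{-5/2}$, for some $C>0$.
\end{corollary}

Schottky covers of surfaces, for which $G$ is free, are the classical examples. Every $M$ has covers to which the theorem applies, for instance those given by the normal closure of a suitable high power of an element \cite{De}.

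The second theorem shows that hyperbolic deck groups are extremal. Its counterpart for random walks is stated as a conjecture in \cite{Ta}.

\begin{theorem}\label{upper}
If $G$ is non-amenable, then for all $x,y\in X$ there is $C$ such that $N_\Gamma(x,y,\rho)\le Ce^{\delta\rho}\rho^{-3/2}$ for $\rho\ge1$.
\end{theorem}

The third theorem is our substitute for the spectral theorem. It proves a strong form of the assumption of \cite{Bo1} for every regular cover, without any knowledge of the growth of $N_\Gamma$.

\begin{theorem}\label{regular}
Let $G$ be arbitrary. For every $x\in X$ there is a non-increasing log-convex function $f>0$, with $f(\rho+1)/f(\rho)\to1$, such that
$$N_\Gamma(x,x,\rho)\sim e^{\delta\rho}f(\rho).$$
In particular $e^{-\delta\rho}N_\Gamma(x,y,\rho)$ is roughly decreasing for all $x,y\in X$.
\end{theorem}

To prove it, we write the number of loops of length about $t+t'$ as a bilinear expression in their two halves. This bilinear form is not positive. A martingale argument shows, however, that for most $t$ and $t'$ the halves lie close to a subspace on which it is positive. The Cauchy--Schwarz inequality then gives log-convexity.

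Section \ref{sec2} contains the estimates which hold up to constants. Theorems \ref{regular} and \ref{upper} are proved in Sections \ref{sec3} and \ref{sec4}, and Theorem \ref{main} in Sections \ref{sec5} and \ref{sec6}. The last two sections borrow several ideas. The bound on spheres and the random barriers are Gou\"ezel's \cite{Go}. The use of an approximate differential equation comes from \cite{GL}, and its formulation through triples of boundary points is close to \cite{LL}. For hyperbolic deck groups, Ancona inequalities in a symbolic model and the description of minimal conformal measures by $\partial G$ are due to Shwartz \cite{Sh} and, at the critical exponent, to Bispo and Stadlbauer \cite{BS}. We need versions which are uniform in the exponent of the Poincar\'e series, and we prove them directly.

\section{Cutting and gluing geodesics}\label{sec2}

\subsection{Basics on geodesics.}
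Greek letters denote elements of $\Gamma_0$, and $|\gamma|=d(o,\gamma o)$. Elements of $G$ are cosets, so $\gamma\in g$ means that $\gamma$ has image $\pi(\gamma)=g$. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on data fixed once and for all, and on any subscripts.

The Gromov product $(x|y)$ based at $o$ extends continuously to $\oX=X\cup\partial X$ and satisfies \cite{NS}
\begin{equation}\label{tri}
e^{-(x|z)}\le e^{-(x|y)}+e^{-(y|z)}.
\end{equation}
We give $\partial X$ the metric $e^{-(\cdot|\cdot)}$. For $z\in\oX$ put $\BB_z(x)=d(o,x)-2(x|z)$ and $c(\alpha,z)=\BB_z(\alpha^{-1}o)$. Then $c$ is a cocycle, $|\alpha\beta|=|\beta|+c(\alpha,\beta o)$, and
\begin{equation}\label{conf}
(\alpha x|\alpha y)=(x|y)+\tfrac12\big(c(\alpha,x)+c(\alpha,y)\big),\qquad(\alpha o|\alpha x)=|\alpha|-(\alpha^{-1}o|x).
\end{equation}

Let $\zeta(t)$ be the point at distance $t$ on the ray $[o,\zeta)$. Let $\gamma_+$ be the endpoint of the ray from $o$ through $\gamma o$ (any point if $\gamma=1$), and $\gamma_-=(\gamma^{-1})_+$. If $(\alpha^{-1}o|\beta o)\le R$ and $|\beta|\to\infty$, then, uniformly in $\alpha$,
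\begin{equation}\label{align}
(\alpha\beta)_-\approx\beta_-,\qquad\alpha^{-1}(\alpha\beta)_+\approx\beta_+,\qquad|\alpha\beta|=|\beta|+c(\alpha,\beta_+)+o(1),
\end{equation}
where $\approx$ means that the distance tends to $0$. Indeed both $((\alpha\beta)^{-1}o|\beta^{-1}o)$ and $(\alpha^{-1}(\alpha\beta)_+|\beta o)$ are at least $|\beta|-R$, and one applies \eqref{tri}.

We fix a smooth compactly supported function $\chi\ge0$ on $X$ with $\sum_{\alpha\in\Gamma_0}\chi\circ\alpha=1$, and set
$$W(x,y)=e^{2\delta(x|y)}\int_{[x,y]}\chi .$$
This kernel is continuous on $\oX^2$, and vanishes when $(x|y)$ is large.

Being normal and infinite, $\Gamma$ has limit set $\partial X$. Thus $\delta>0$, the action of $\Gamma$ on $\partial X$ is minimal, and the pairs of fixed points of its elements are dense in $\partial X^2$. Since $\partial X$ is connected, the translation lengths $\ell(\gamma)$, $\gamma\in\Gamma$, generate a dense subgroup of $\RR$ \cite[Chapter 1]{Ro1}.

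Fix $\zeta_1,\zeta_2\in\partial X$ with $(\zeta_1|\zeta_2)=0$. By \eqref{tri}, the open sets $V_i=\{e^{-(\cdot|\zeta_i)}>1/4\}$ cover $\oX$.

\begin{lemma}\label{move}
For every $R$ there is a finite set $F\subset\Gamma$ such that, for all $\zeta\in\partial X$ and $i\in\{1,2\}$, some $\omega\in F$ maps $V_i$ into $\{(\cdot|\zeta)>R\}$.
\end{lemma}

\textbf{Proof.} Take a high power of an element whose repelling and attracting points are close to $\zeta_i$ and $\zeta$. It also works for the points near $\zeta$, and $\partial X$ is compact. \fin

Given $\alpha,\beta\in\Gamma_0$, apply this with $R=1$ and a point $\zeta$ such that $(\alpha^{-1}o|\zeta)=0$. We obtain $\gamma=\alpha\omega\beta$ with
$$\pi(\gamma)=\pi(\alpha)\pi(\beta),\qquad|\gamma|=|\alpha|+|\beta|+O(1),$$
and an integer $0\le j\le|\gamma|$ with $d(\alpha o,\gamma_+(j))=O(1)$. We call this \textbf{gluing}. The map $(\alpha,\beta)\mapsto(\gamma,j)$ has fibres of bounded size.

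\subsection{Cubes and conformal measures.}
The space $\partial X$ is Ahlfors regular, hence doubling. By \cite{HK} there are $\tau>0$ and nested finite Borel partitions $\QQ_0=\{\partial X\},\QQ_1,\dots$ such that each \textbf{cube} $Q\in\QQ_k$ has diameter $\lesssim e^{-k\tau}$ and contains a ball of radius $\gtrsim e^{-k\tau}$ about a point $\zeta_Q$. Its \textbf{cone} is
$$\hat Q=\{\gamma\in\Gamma_0:\gamma_+\in Q,\ |\gamma|\ge k\tau\}.$$
Fix a bounded Borel fundamental domain $\Omega\ni o$ for $\Gamma_0$, and $D\ge\tau+1$ with $\Omega\subset B(o,D)$. Let $A_t=\{\alpha\in\Gamma_0:||\alpha|-t|\le D\}$. We say that $\alpha$ is \textbf{adapted} to $Q\in\QQ_k$ if $d(\alpha o,\zeta(k\tau))\le D$ for some $\zeta\in Q$. This implies $\alpha\in A_{k\tau}$.

\begin{lemma}\label{cube}
Let $\alpha$ be adapted to $Q\in\QQ_k$.
\begin{enumerate}
\item If $\alpha x\in Q\cup\hat Qo$, then $(\alpha^{-1}o|x)=O(1)$ and $c(\alpha,x)=k\tau+O(1)$.
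\item There is a constant $R_0$ such that $\alpha x\in Q\cup\hat Qo$ whenever $x\in\partial X\cup\Gamma_0o$ and $(x|\alpha^{-1}\zeta_Q)>R_0$.
\end{enumerate}
Every cube has at least one and $O(1)$ adapted elements. Every element of $A_{k\tau}$ is adapted to at least one and $O(1)$ cubes of $\QQ_k$.
\end{lemma}

\textbf{Proof.} By \eqref{tri} we have $(\alpha o|y)\ge k\tau-O(1)$ for $y\in Q\cup\hat Qo$, so \eqref{conf} gives (1). For $x$ as in (2) and $R_0$ large, \eqref{tri} and (1) bound $(\alpha^{-1}o|x)$ independently of $R_0$. Hence $(\alpha x|\zeta_Q)\ge k\tau+R_0-O(1)$, which gives (2). For the last assertions, the points $\zeta(k\tau)$, $\zeta\in Q$, form a set of bounded diameter. An element $\alpha\in A_{k\tau}$ is adapted to the cube containing $\alpha_+$. If it is adapted to several cubes $Q$, the sets $\alpha^{-1}Q$ are disjoint and contain balls of radius $e^{-R_0}$. \fin

We let $\Gamma_0$ act on measures on $\partial X$ and on $\partial X\times\RR$ by
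$$\alpha\mu(f)=\int f(\alpha\zeta)e^{-\delta c(\alpha,\zeta)}d\mu,\qquad\alpha\sigma(f)=\int f\big(\alpha\zeta,r+c(\alpha,\zeta)\big)e^{-\delta c(\alpha,\zeta)}d\sigma.$$
Note that $\alpha(\mu\otimes dr)=\alpha\mu\otimes dr$, and that total masses satisfy $\|\alpha\mu\|\le e^{\delta|\alpha|}\|\mu\|$. A \textbf{conformal measure} is a non-zero finite measure on $\partial X$ fixed by $\Gamma$. Such measures exist by Patterson's construction, they have full support, and $G$ acts on them. The following is a form of Roblin's shadow principle \cite{Ro2}.

\begin{lemma}\label{shadow}
Uniformly over conformal measures $\mu$, and over $\alpha$ adapted to $Q\in\QQ_k$,
$$\mu(Q)\asymp e^{-\delta k\tau}\|\alpha^{-1}\mu\|\qquad\text{and}\qquad\sum_{\beta\in A_{k\tau}}\|\beta\mu\|\asymp e^{\delta k\tau}\|\mu\|.$$
\end{lemma}

\textbf{Proof.} The measure $\mu'=\alpha^{-1}\mu$ is conformal, and $\mu(Q)\asymp e^{-\delta k\tau}\mu'(\alpha^{-1}Q)$ by Lemma \ref{cube}(1). Lemmas \ref{move} and \ref{cube}(2) give $\mu'(\alpha^{-1}Q)\gtrsim\mu'(V_i)$ for $i=1,2$, which proves the first estimate. For the second, sum over adapted pairs and use $A_{k\tau}^{-1}=A_{k\tau}$. \fin

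\subsection{Rough convexity.}
The first part of the next lemma is classical, see \cite{NN}.

\begin{lemma}\label{convex}
Let $F:\RR_+\to\RR$ be locally bounded, with $\limsup F(t)/t=0$.
\begin{enumerate}
\item Suppose that $F(\frac{t+t'}2)\le\frac12(F(t)+F(t'))+\ep$ for $t,t'\ge T$. Then the convex envelope $F_T$ of $F|_{[T,\infty)}$ satisfies $F-2\ep\le F_T\le F$. It is non-increasing and its slope tends to $0$.
\item If such a $T$ exists for every $\ep>0$, then $F$ differs by $o(1)$ from a non-increasing convex function.
\end{enumerate}
\end{lemma}

\textbf{Proof.} (1) Let $m$ be the supremum, on a compact interval in $[T,\infty)$, of $F$ minus its chord. Each point of the interval is the midpoint of an endpoint and of another point of the interval. Thus $m\le m/2+\ep$, which gives $F_T\ge F-2\ep$. The rest follows from convexity and $\limsup F_T(t)/t=0$.

(2) By (1), $F$ has a limit in $[-\infty,\infty)$. If it is finite, take a constant. Otherwise fix $\ep$ and $T$. As $t\to\infty$, a supporting line of $F_T$ at $t$ has slope tending to $0$ and stays below $F_T$, so it tends to $-\infty$ uniformly on $[0,T]$. It thus eventually lies below $F$ on $\RR_+$. Hence the envelope $F_0$ satisfies $F_0(t)\ge F(t)-2\ep$ for large $t$. \fin

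Let $U(t)$ be the norm in $\ell^2(G)$ of $g\mapsto e^{-\delta t}\sharp(A_t\cap g)$, and let
$$\mathcal N_r(T)=e^{-\delta T}\sharp\{\gamma\in\Gamma:||\gamma|-T|\le r\}.$$

\begin{proposition}\label{rough}
There is $r_0$ such that $U(T/2)^2\lesssim\mathcal N_{r_0}(T)$, and $\mathcal N_r(t+t')\lesssim_rU(t)U(t')$ for every $r$. The function $U$ is comparable to a non-increasing function. Moreover:
\begin{enumerate}
\item $U(t')\lesssim_\eta e^{\eta|t-t'|}U(t)$ for every $\eta>0$;
\item $U(t')\asymp U(t)$ if $|t-t'|\le K$ and $t\ge t_0(K)$, with constants independent of $K$.
\end{enumerate}
\end{proposition}

\textbf{Proof.} The number of pairs $(\alpha,\beta)\in A_t^2$ with $\alpha\beta\in\Gamma$ is $e^{2\delta t}U(t)^2$. Gluing them gives the first inequality, since $j=t+O(1)$. Conversely, an element counted by $\mathcal N_r(t+t')$ can be written $\alpha\omega\beta$ with $\alpha\in A_t$, $\beta\in A_{t'}$ and $|\omega|\le2D+r$. For each $\omega$, the Cauchy--Schwarz inequality bounds the number of such products lying in $\Gamma$ by $e^{\delta(t+t')}U(t)U(t')$.

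It follows that $U(\frac{t+t'}2)^2\lesssim U(t)U(t')$, and that $\limsup\frac1t\log U(t)=0$ by definition of $\delta$. The remaining assertions follow from Lemma \ref{convex}(1) applied to $\log U$. \fin

\subsection{Poincar\'e series.}\label{series}
For $s\in(\delta,\delta+1]$ we set
$$P_s(g)=\sum_{\gamma\in g}e^{-s|\gamma|},\quad P_s(a,b)=P_s(a^{-1}b),\quad I(s)=\sum_{g\in G}P_s(g)^2,\quad\Sigma_p(s)=\sum_{\gamma\in\Gamma}|\gamma|^pe^{-s|\gamma|}.$$
These are finite since $U$ is bounded. We often omit $s$; all estimates are uniform in it.

Give $G$ the word length $|g|$ associated with the generators $\pi(\alpha)$, $|\alpha|\le2D+1$. We have $P(g)=P(g^{-1})$, and the obvious \textbf{Harnack inequality} $P(agb)\le C^{|a|+|b|}P(g)$.

For $x\in\alpha\Omega$ put $\pi(x)=\pi(\alpha)$. An \textbf{arc} from $a$ to $b$ is an element $\gamma\in a^{-1}b$, and its weight is $e^{-s|\gamma|}$. Its \textbf{trace} is the sequence $a\pi(\gamma_+(j))$ for $j=0,1,\dots,\lfloor|\gamma|\rfloor,|\gamma|$. This is a path from $a$ to $b$ with steps of length at most $1$. The trace of $\zeta\in\partial X$ is $(\pi(\zeta(j)))_{j\ge0}$.

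The total weight of the arcs from $a$ to $b$, counted once for each choice of times $j_1\le\dots\le j_p$ at which the trace is at $g_1,\dots,g_p$, is at most
\begin{equation}\label{cut}
C^pP(a,g_1)P(g_1,g_2)\cdots P(g_p,b).
\end{equation}
To see this, let $\gamma_+(j_i)\in\alpha_i\Omega$ and cut $\gamma$ into $\alpha_1,\alpha_1^{-1}\alpha_2,\dots,\alpha_p^{-1}\gamma$. The length of each piece is within $2D$ of the corresponding time gap, and $\alpha_i$ determines $j_i$ up to $O(1)$. If a time gap is required to exceed $T$, the corresponding factor can be restricted to elements of length at least $T-2D$.

\begin{lemma}\label{super}
$P(g)P(g')\lesssim P(1)P(gg')$ for all $g,g'\in G$.
\end{lemma}

\textbf{Proof.} For an arc $\gamma$ from $1$ to $gg'$, let $Z(\gamma)$ be the number of visits of its trace to a ball of large fixed radius about $g$. Gluing gives $\sum e^{-s|\gamma|}Z\gtrsim P(g)P(g')$, while \eqref{cut} gives $\sum e^{-s|\gamma|}Z^2\lesssim P(g)P(1)P(g')$. Apply the Cauchy--Schwarz inequality. \fin

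\section{The orbital function of an arbitrary regular cover}\label{sec3}

We prove a weighted version of Theorem \ref{regular}. The theorem itself is the case $\phi=1$, since $o$ is arbitrary and $N_\Gamma(x,y,\rho)$ lies between the two numbers $N_\Gamma(x,x,\rho\pm d(x,y))$.

\begin{theorem}\label{weighted}
Let $\phi>0$ be continuous on $\partial X$. There is a non-increasing log-convex function $f$, with $f(\rho+1)/f(\rho)\to1$, such that
$$\sum_{\gamma\in\Gamma,\ |\gamma|\le\rho}\phi(\gamma_+)\phi(\gamma_-)\sim e^{\delta\rho}f(\rho).$$
\end{theorem}

\subsection{Reduction to a ratio limit theorem.}
Fix a conformal measure $\mu$, and put $h(g)=\|g\mu\|$ and $\hat\mu_g=g\mu/h(g)$. Fix $\varphi_0\ge0$ in $C_c(\RR)$, of integral $1$ and positive on $[-r_0,r_0]$. On $\partial X\times\RR$ consider the measures
$$\sigma_{g,t}=\sum_{\gamma\in g}e^{-\delta|\gamma|}\phi(\gamma_-)\,\DD_{(\gamma_+,\,|\gamma|-t)},$$
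and set $m_t(g)=\int e^{-|r|}d\sigma_{g,t}$ and $v_t(g)=\int\varphi_0(r)\,d\sigma_{g,t}$. By Proposition \ref{rough}(1),
\begin{equation}\label{mass}
\|v_t\|_2\lesssim\|m_t\|_2\lesssim\sum_{j\ge0}e^{-|j-t|}U(j)\lesssim U(t).
\end{equation}
For $u\in C_c(\partial X\times\RR)$ define
$$\mathcal E_{g,t}(u)=\sigma_{g,t}(u)-v_t(g)\,(\hat\mu_g\otimes dr)(u),\qquad E_t(u)=U(t)^{-2}\sum_{g\in G}\mathcal E_{g,t}(u)^2.$$

\begin{proposition}\label{ratio}
For every $u$ we have $\displaystyle\lim_{K\to\infty}\limsup_{t\to\infty}\frac1K\sum_{j=0}^{K-1}E_{t+j\tau}(u)=0$.
\end{proposition}

We first deduce the theorem from this proposition.

\medskip
\textbf{Proof of Theorem \ref{weighted}.} For $\varphi\in C_c(\RR)$ let
$$\lambda_T(\varphi)=\sum_{\gamma\in\Gamma}e^{-\delta|\gamma|}\phi(\gamma_+)\phi(\gamma_-)\varphi(|\gamma|-T),\qquad z(T)=\lambda_T(\varphi_0).$$
By Proposition \ref{rough}, $z(T)\asymp U(T/2)^2$.

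In $\lambda_{t+t'}(\varphi)$ we insert $1=\sum_\alpha\int\chi(\alpha\gamma_+(p))\varphi_0(p-t)\,dp$ and write $\gamma=\alpha^{-1}\beta$, so that $\alpha$ and $\beta$ run over a common coset. As $t,t'\to\infty$ we get
\begin{equation}\label{halves}
\lambda_{t+t'}(\varphi)=\sum_{g\in G}\iint F\,d\sigma_{g,t}\,d\sigma_{g,t'}+o\big(U(t)U(t')\big),
\end{equation}
where $F$ is the continuous compactly supported function
$$F(\zeta,r;\zeta',r')=e^{2\delta(\zeta|\zeta')}\varphi\big(r+r'-2(\zeta|\zeta')\big)\int_{[\zeta,\zeta']}\chi(x)\,\varphi_0\big(r+\BB_\zeta(x)\big)dx.$$
Indeed, for a pair $(\alpha,\beta)$ which contributes to either side, the numbers $|\alpha|-t$, $|\beta|-t'$ and $(\alpha o|\beta o)$ are bounded. By \eqref{align}, its two contributions differ by $o(1)e^{-\delta(|\alpha|+|\beta|)}$. These errors add up to $o(1)\sum_gm_t(g)m_{t'}(g)$, and \eqref{mass} applies.

Note that $\iint F\,dr\,dr'=W\int\varphi$. If we replace each $\sigma_{g,t}$ by $v_t(g)\hat\mu_g\otimes dr$, the sum in \eqref{halves} therefore becomes $S(t,t')\int\varphi$, where
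$$S(t,t')=\sum_{g\in G}(\hat\mu_g\otimes\hat\mu_g)(W)\,v_t(g)v_{t'}(g).$$
The kernel $S$ is positive semi-definite. To control the replacement, approximate $F$ uniformly by a finite sum of products $u_i\otimes u_i'$ supported in a fixed compact set. By \eqref{mass} and the Cauchy--Schwarz inequality, the error is a small multiple of $U(t)U(t')$ as soon as all the numbers $E_t(u_i)$ and $E_{t'}(u'_i)$ are small enough. Given $\varphi$ and $\ep>0$, Proposition \ref{ratio} thus provides a set of \emph{good times} and an integer $K$ with two properties. For large $t$, more than half of the numbers $t+j\tau$, $0\le j<K$, are good. For good $t$ and $t'$,
\begin{equation}\label{good}
\Big|\lambda_{t+t'}(\varphi)-S(t,t')\int\varphi\Big|\le\ep\,U(t)U(t').
\end{equation}

Suppose first that $\int\varphi=0$. For large $T$ there is $j<K$ such that $T/2+j\tau$ and $T/2-j\tau$ are both good. Then $|\lambda_T(\varphi)|\lesssim\ep z(T)$ by Proposition \ref{rough}(2). Since $\ep$ is arbitrary, $\lambda_T/z(T)$ converges vaguely to Lebesgue measure. In particular $z(T+r)\sim z(T)$ for each fixed $r$.

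Now take $\varphi=\varphi_0$. For good $t,t'$, apply \eqref{good} to the pairs $(t,t')$, $(t,t)$ and $(t',t')$. Since $S(t,t')^2\le S(t,t)S(t',t')$, we find
$$z(t+t')\le(1+O(\ep))\sqrt{z(2t)z(2t')}.$$
Any two large times become good after adding a common $j\tau$ with $j<K$. As $z(T+r)\sim z(T)$, the inequality extends to all large $t,t'$. By Lemma \ref{convex}(2), $z$ is asymptotic to a non-increasing log-convex function.

Finally, the sum in the theorem equals $e^{\delta\rho}\int_{r\le0}e^{\delta r}d\lambda_\rho(r)$. By Proposition \ref{rough} we have $\lambda_\rho([-j-1,-j])\lesssim e^{\delta j/2}z(\rho)$ for $j\ge0$. Vague convergence then shows that the sum is asymptotic to $e^{\delta\rho}z(\rho)/\delta$. \fin

\subsection{The martingale argument.}
Fix non-negative functions $\varphi_1,\varphi_2,\ldots\in C_c(\RR)$ whose integrals determine any Radon measure. Given $g'\in G$ and $T>0$, define functions on $\partial X$ by
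$$M^i_k=\frac{\sigma_{g',T}(1_Q\otimes\varphi_i)}{g'\mu(Q)}\quad\text{on }Q\in\QQ_k.$$
For each $i$ they form a martingale with respect to $g'\mu$. Whenever $\alpha$ is adapted to $Q\in\QQ_k$, we relate $(g',T)$ to a pair $(g,t)$ by
$$g'=\pi(\alpha)g,\qquad T=t+k\tau.$$
Lemmas \ref{shadow} and \ref{cube}(1) give, when $t$ is large in terms of $\varphi_i$,
\begin{equation}\label{size}
g'\mu(Q)\asymp e^{-\delta k\tau}h(g),\qquad\sigma_{g',T}(1_Q\otimes\varphi_i)\lesssim_ie^{-\delta k\tau}m_t(g).
\end{equation}

\begin{lemma}\label{rigid}
Given $u$ and $\ep>0$, there is an integer $L$ such that for all $t\ge L$, all $g\in G$ and all adapted pairs $(Q,\alpha)$ of any generation $k$,
$$\mathcal E_{g,t}(u)^2\le\ep\,m_t(g)^2+\frac{L\,h(g)^2}{g'\mu(Q)}\sum_{i\le L}\int_Q(M^i_{k+L}-M^i_k)^2\,d(g'\mu).$$
\end{lemma}

\textbf{Proof of Proposition \ref{ratio}.} Take $T=t+K\tau$ and
$$q(k)=\sum_{i\le L}\sum_{g'\in G}h(g')\int(M^i_k)^2\,d(g'\mu).$$
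This is a non-decreasing function of $k$. Give the triple $(g,Q,\alpha)$ the weight $h(g')\,g'\mu(Q)/h(g)^2\asymp e^{-\delta k\tau}h(g')/h(g)$. By Lemma \ref{shadow}, for fixed $g$ and $k$ these weights have sum $\asymp1$. Hence \eqref{size} and \eqref{mass} give $q(K+L)\lesssim_LU(t-L\tau)^2$ for large $t$. Summing Lemma \ref{rigid} with the same weights, and using the orthogonality of martingale increments, we get
$$U(T-k\tau)^2E_{T-k\tau}(u)\lesssim\ep\,U(T-k\tau)^2+L\big(q(k+L)-q(k)\big).$$
We add these inequalities for $1\le k\le K$ and use Proposition \ref{rough}(2). The upper limit in the statement is then at most $C\ep+C_L/K$, with $C$ independent of $\ep$. \fin

\textbf{Proof of Lemma \ref{rigid}.} Suppose that there is a counterexample $(t,g,Q,\alpha)$ for every $L$. We let $L\to\infty$ and pass to subsequences freely.

The measures $\hat\mu_g$ converge to a conformal probability measure $\mu_\infty$. The measures $\sigma_{g,t}/m_t(g)$ converge vaguely to a measure $\sigma$, which is fixed by $\Gamma$ because of \eqref{align}. By Lemma \ref{cube}, the sets $\alpha^{-1}Q$ contain a fixed open ball $B$. The functions $c(\alpha,\cdot)-k\tau$ are bounded on $B$ and, by \eqref{tri}, uniformly Lipschitz there. They converge uniformly to a function $\kappa$. Since $\mathcal E_{g,t}(u)/m_t(g)$ is bounded, the failure of the inequality implies that, for fixed $i$ and $l$,
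\begin{equation}\label{flat}
\frac{h(g)}{m_t(g)\,g'\mu(Q)}\int_Q|M^i_{k+l}-M^i_k|\,d(g'\mu)\longrightarrow0.
\end{equation}
By \eqref{size}, the value of $h(g)M_k^i/m_t(g)$ on $Q$ converges to some number $a_i$.

Let $\psi\in C_c(B)$ and $\psi'=\psi\circ\alpha^{-1}$. By \eqref{conf}, the oscillation of $\psi'$ on the cubes of $\QQ_{k+l}$ is at most some $\eta_l$, which does not depend on $L$ and tends to $0$ as $l\to\infty$. Therefore
$$\Big|\sigma_{g',T}(\psi'\otimes\varphi_i)-\int\psi'M^i_k\,d(g'\mu)\Big|\le\eta_l\,\sigma_{g',T}(1_Q\otimes\varphi_i)+\|\psi\|_\infty\int_Q|M^i_{k+l}-M^i_k|\,d(g'\mu).$$
Multiply by $e^{\delta k\tau}/m_t(g)$, let $L\to\infty$, and then let $l\to\infty$. The right side tends to $0$ by \eqref{size} and \eqref{flat}. Using \eqref{align} on the left side, we obtain
$$\int\psi(\zeta)e^{-\delta\kappa(\zeta)}\varphi_i\big(r+\kappa(\zeta)\big)\,d\sigma=a_i\int\psi e^{-\delta\kappa}\,d\mu_\infty.$$
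So, in the coordinates $(\zeta,r+\kappa(\zeta))$, the restriction of $\sigma$ to $B\times\RR$ is a product $\mu_\infty\otimes\theta$.

Each $\omega\in\Gamma$ fixes both $\sigma$ and $\mu_\infty$. Hence $\theta$ is invariant under translation by $c(\omega,\zeta)+\kappa(\omega\zeta)-\kappa(\zeta)$ for $\mu_\infty$-almost every $\zeta\in B\cap\omega^{-1}B$. By continuity and full support, this holds for every such $\zeta$. At the attracting point of $\omega$ the translation is $\ell(\omega)$, and by minimality every non-trivial element of $\Gamma$ has a conjugate with attracting point in $B$. Thus $\theta$ is invariant under a dense subgroup of $\RR$, and $\theta=a\,dr$ for some $a\ge0$.

The $\Gamma$-translates of $B$ cover $\partial X$, so $\sigma=a\,\mu_\infty\otimes dr$ everywhere. Then $v_t(g)/m_t(g)\to a$ and $\mathcal E_{g,t}(u)/m_t(g)\to0$. This contradicts $\mathcal E_{g,t}(u)^2>\ep\,m_t(g)^2$. \fin

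\section{The upper bound for non-amenable deck groups}\label{sec4}

In this section $G$ is non-amenable. We compare two estimates of the distance from $1$ of a point chosen at random on a loop. The first says that this distance is large, by non-amenability. The second says that it is at most diffusive, by reversibility.

\begin{lemma}\label{far}
$I^2\lesssim P(1)\sum_b(1+|b|)P(b)^2$.
\end{lemma}

\begin{lemma}\label{near}
$\sum_b|b|P(b)^2\lesssim I+\sqrt{I\,\Sigma_2}$.
\end{lemma}

\textbf{Proof of Theorem \ref{upper}.} Write $s=\delta+\ep$, and let $f$ be given by Theorem \ref{weighted} for $\phi=1$. Since $f\asymp\mathcal N_{r_0}$, we have $\Sigma_p\asymp\int_0^\infty\rho^pf(\rho)e^{-\ep\rho}d\rho$. As $f(2\rho)\le f(\rho)$, this gives $\Sigma_2\lesssim\Sigma_1/\ep$. Also $\Sigma_1\lesssim I$ by \eqref{cut}. The two lemmas now yield
$$-\partial_sP_s(1)=\Sigma_1\lesssim I\lesssim P_s(1)\,\ep^{-1/2}.$$
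Integrating shows that $\log P_s(1)$ is bounded. Hence
\begin{equation}\label{conv}
P_\delta(1)<\infty\qquad\text{and}\qquad\Sigma_1\lesssim\ep^{-1/2}.
\end{equation}
For $\ep=1/\rho$, monotonicity of $f$ gives $\rho^2f(\rho)\lesssim\Sigma_1\lesssim\rho^{1/2}$. Changing the base points only changes the constant. \fin

For $E\subset\Gamma_0$ let $P^b(E)=\sum_{\gamma\in E\cap b}e^{-s|\gamma|}$. If $\alpha\in g$ is adapted to $Q\in\QQ_k$, then
\begin{equation}\label{cone}
P^b(\hat Q)\asymp e^{-sk\tau}P(g,b).
\end{equation}
The upper bound follows from Lemma \ref{cube}(1). For the lower bound, Lemmas \ref{move} and \ref{cube}(2) provide $\omega_1,\omega_2$ in a fixed finite subset of $\Gamma$ such that
\begin{equation}\label{into}
\alpha\omega_i\beta\in\hat Q\quad\text{whenever }\beta o\in V_i.
\end{equation}
Since $D\ge\tau$, Lemma \ref{cube} also gives the following estimate for the sum over adapted pairs of all generations:
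\begin{equation}\label{occ}
\sum_{(Q,\alpha):\ \alpha\in g}e^{-sk\tau}\asymp P(g).
\end{equation}

\subsection{Loops travel far.}\

\textbf{Proof of Lemma \ref{far}.} Put $R_b(Q)=P^b(\hat Q)/P^1(\hat Q)$. By \eqref{cone} we have $R_b(Q)\asymp P(g,b)/P(g)$, so that $|\log R_b(Q)|\lesssim1+|b|$. Let $H(x)=x\log x-x+1\ge0$. For $l\ge1$, we claim that the sum over all $k$ and all $Q\in\QQ_k$, $Q'\in\QQ_{k+l}$ with $Q'\subset Q$ satisfies
\begin{equation}\label{entropy}
\sum P^1(\hat Q')R_b(Q)\,H\Big(\frac{R_b(Q')}{R_b(Q)}\Big)\lesssim l\,(1+|b|)P(b).
\end{equation}
Indeed the general term equals
$$P^b(\hat Q')\big(\log R_b(Q')-\log R_b(Q)\big)+\big(R_b(Q)P^1(\hat Q')-P^b(\hat Q')\big).$$
For each $\gamma\in b$, the logarithms telescope along the cones containing $\gamma$ and leave at most $2l$ terms. The second parts add up to at most $\sum_kP^b\{k\tau\le|\gamma|<(k+l)\tau\}\le lP(b)$.

Let $\eta>0$ be small. By Kesten's theorem \cite{Ke}, there is a finitely supported probability measure on $G$ whose convolution operator on $\ell^2(G)$ has norm at most $\eta$. Hence, for each $s$, some $a$ in its support satisfies $\sum_bP(1,b)P(a,b)\le\eta I$.

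Let $\alpha\in g$ be adapted to $Q\in\QQ_k$. Applying \eqref{into} to a fixed lift of $a$, we find an element of $ga\cap\hat Q$ of length $k\tau+O_\eta(1)$. It is adapted to a cube $Q'\subset Q$ of generation $k+O_\eta(1)$. By \eqref{cone}, the cosine of the angle between the vectors $(R_b(Q))_b$ and $(R_b(Q'))_b$ of $\ell^2(G)$ is at most $C\eta$, with $C$ independent of $\eta$. We fix $\eta$ so that $C\eta\le1/2$. Then $Q'\ne Q$ and
\begin{equation}\label{angle}
\sum_b\big(R_b(Q')-R_b(Q)\big)^2\gtrsim\sum_bR_b(Q)^2\asymp\frac I{P(g)^2}.
\end{equation}

By the Harnack inequality, $R_b(Q')/R_b(Q)$ is bounded and $P^1(\hat Q')\asymp e^{-sk\tau}P(g)$. On bounded intervals $H(x)\gtrsim(x-1)^2$. By Lemma \ref{super}, $R_b(Q)\lesssim P(1)P(b)/P(g)^2$. Keeping only the pairs $(Q,Q')$ just constructed, we deduce from \eqref{entropy} that
$$\sum_{(Q,\alpha)}e^{-sk\tau}P(g)^3\big(R_b(Q')-R_b(Q)\big)^2\lesssim P(1)(1+|b|)P(b)^2.$$
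Sum over $b$. By \eqref{angle} and \eqref{occ}, the left side becomes $\gtrsim I^2$. \fin

\subsection{Loops are diffusive.}\

\textbf{Proof of Lemma \ref{near}.} The function $\Phi(x)=\sum_\alpha\chi(\alpha^{-1}x)|\pi(\alpha)|$ is $\Gamma$-invariant, equals $|\pi(x)|+O(1)$, and has bounded first and second derivatives. By \eqref{cut}, $\sum_{\gamma\in\Gamma}e^{-s|\gamma|}(1+|\gamma|)\lesssim I$. Gluing, followed by an integration by parts, therefore gives
\begin{align*}
\sum_b|b|P(b)^2&\lesssim I+\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\int_0^{|\gamma|}\Phi(\gamma_+(t))\,dt\\
&=O(I)+\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\int_0^{|\gamma|}(|\gamma|-t)\,\frac d{dt}\Phi(\gamma_+(t))\,dt.
\end{align*}
Insert $1=\sum_\alpha\chi(\alpha\gamma_+(t))$ and put $\beta=\alpha\gamma$, so that $|\gamma|-t=|\beta|+O(1)$. Up to $O(I)$, the last sum is
$$\sum_g\sum_{\alpha,\beta\in g}e^{-s|\alpha|-s|\beta|}\mathcal A_g(\alpha o,\beta o)\,|\beta|,\qquad\mathcal A_g(x,y)=e^{2s(x|y)}\int_{[x,y]}\chi\,d(\Phi\circ\alpha^{-1}).$$
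The kernel $\mathcal A_g$ depends only on the coset $g$ of $\alpha$, and it is antisymmetric.

Call a function $\psi$ \emph{regular} if $\psi=O(1)$ and $\psi(y)-\psi(y')=O(e^{-(y|y')})$. The functions $\mathcal A_g(x,\cdot)$ are uniformly regular. This follows from \eqref{tri} and from comparison with the hyperbolic plane: if $[x,y]$ meets the support of $\chi$ and $(y|y')$ is large, then $[x,y]$ and $[x,y']$ are $O(e^{-(y|y')})$-close near $o$, and hence so are their tangent vectors.

Let $\mathbb E_g$ denote the average over $\beta\in g$ with weights $e^{-s|\beta|}$, and let $\psi_g$ be the corresponding average of $\mathcal A_g$ in its first variable. Then $\psi_g$ is regular, and $\mathbb E_g\psi_g(\beta o)=0$ by antisymmetry. The sum to be estimated is $\sum_gP(g)^2\,\mathbb E_g[\psi_g(\beta o)|\beta|]$. By the Cauchy--Schwarz inequality it is enough to prove that
\begin{equation}\label{cov}
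\sum_gP(g)^2\,\big(\mathbb E_g[\psi_g(\beta o)|\beta|]\big)^2\lesssim I+\Sigma_2.
\end{equation}

We prove this for any uniformly regular family of mean zero, and may assume that all $\psi_g$ are supported in the same $V_i$. Indeed, let $\theta_1+\theta_2=1$ be a regular partition of unity subordinate to $V_1,V_2$. Let $\theta_0\ge0$ be regular, supported in $V_1\cap V_2$ and equal to $1$ near a point of $\partial X$. By Lemma \ref{move}, $\mathbb E_g\theta_0\gtrsim1$. Then $\psi_g$ is the sum of the two functions $\theta_i\psi_g-\theta_0\,\mathbb E_g(\theta_i\psi_g)/\mathbb E_g\theta_0$.

We work in $L^2(\Gamma,P^1)$. Let $\Pi_k$ be the conditional expectation for the partition of $\Gamma$ into the cones of generation $k$ and the singletons $\{\gamma\}$ with $|\gamma|<k\tau$. Let $\Delta_k$ be the image of $\gamma\mapsto|\gamma|$ under $\Pi_{k+1}-\Pi_k$. Then $\sum_k\|\Delta_k\|^2\le\Sigma_2$.

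Let $\alpha\in g^{-1}$ be adapted to $Q\in\QQ_k$. With $\omega_i$ as in \eqref{into}, define a function on $\Gamma$ by
$$\tilde\psi(\alpha\omega_i\beta)=\psi_g(\beta o)\,e^{s(|\alpha\omega_i\beta|-|\beta|-k\tau)}\qquad(\beta\in g).$$
It is supported in $\hat Q$ and has integral zero, so $\Pi_k\tilde\psi=0$. By Lemma \ref{cube}(1), \eqref{tri} and \eqref{conf}, we have $\tilde\psi-\Pi_{k+j}\tilde\psi=O(e^{-j\tau})1_{\hat Q}$. Hence
$$\big|\langle\tilde\psi,|\cdot|\rangle\big|=\Big|\sum_{j\ge0}\langle\tilde\psi-\Pi_{k+j}\tilde\psi,\Delta_{k+j}\rangle\Big|\lesssim P^1(\hat Q)^{1/2}\sum_{j\ge0}e^{-j\tau}\|\Delta_{k+j}1_{\hat Q}\|.$$
On the other hand $|\alpha\omega_i\beta|=k\tau+|\beta|+O(1)$ on the support of $\tilde\psi$, so
$$\langle\tilde\psi,|\cdot|\rangle=e^{-sk\tau}P(g)\big(\mathbb E_g[\psi_g(\beta o)|\beta|]+O(1)\big).$$
Together with \eqref{cone}, these two relations give
$$e^{-sk\tau}P(g)\,\big(\mathbb E_g[\psi_g(\beta o)|\beta|]\big)^2\lesssim e^{-sk\tau}P(g)+\sum_{j\ge0}e^{-j\tau}\|\Delta_{k+j}1_{\hat Q}\|^2.$$
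Summing over all adapted pairs and using \eqref{occ}, we obtain \eqref{cov}. \fin

\section{Hyperbolic deck groups}\label{sec5}

From now on $G$ is non-elementary and hyperbolic; see \cite{GH} for background. We write $\langle a|b\rangle$ for its Gromov product based at $1$, and $B(g,n)$ for its balls. By \eqref{conv}, the estimates of Subsection \ref{series} extend to $s=\delta$, and Lemma \ref{super} reads $P(g)P(g')\lesssim P(gg')$.

\subsection{Arcs follow the geodesics of $G$.}
This subsection adapts \cite[Lemmas 2.5 and 2.6]{Go}.

\begin{lemma}\label{sphere}
The numbers $S_k=\sum_{|g|=k}P_s(g)^2$ are bounded, uniformly in $k$ and $s\ge\delta$.
\end{lemma}

\textbf{Proof.} For $g,g'\in G$ there is $a$ of bounded length with $|gag'|\ge|g|+|g'|-O(1)$. When $|g|$ and $|g'|$ are prescribed, the map $(g,g')\mapsto gag'$ has bounded fibres. Thus $S_kS_l\lesssim\sum_{|j|\le C}S_{k+l+j}$. For $s>\delta$ the supremum $m$ of the $S_k$ is finite, and $m^2\lesssim m$. Now let $s\to\delta$. \fin

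\begin{proposition}\label{ancona}
Given $R$, there is a sequence $\ep_n\to0$ with the following property for large $n$. If $\langle a|b\rangle\le R$, the arcs from $a$ to $b$ whose trace avoids $B(1,n)$ have total weight at most $\ep_nP(a)P(b)$. Consequently
\begin{equation}\label{mult}
P(a,b)\asymp_RP(a)P(b)\qquad\text{if }\langle a|b\rangle\le R.
\end{equation}
\end{proposition}

\textbf{Proof.} For some $\eta>0$ there is a metric $\vartheta$ on $G$ with $\vartheta(g,g')\asymp e^{-\eta\langle g|g'\rangle}$ for $g\ne g'$. Neighbours satisfy $\vartheta(g,g')\le C_0e^{-\eta|g|}$.

We claim that a trace avoiding $B(1,n)$ contains, for some integer $N\ge n$, a subpath in $\{|g|\ge N\}$ whose endpoints $x,y$ lie in $B(1,2N)$ and satisfy $\vartheta(x,y)\ge1/N$. To see this, let $N_0$ be the distance from $1$ to the trace, and cut the trace at its first and last visits to each ball $B(1,2^jN_0)$. If none of the pieces is as claimed, then $\vartheta(a,b)\le(1+2\sum_{j\ge0}2^{-j})/N_0\le5/n$. This is false when $n$ is large in terms of $R$.

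Fix $N,x,y$. Choose $u$ uniformly in $[0,1]$, and for $1\le i\le N$ consider the barrier
$$Y_i=\Big\{g:\ |g|\ge N,\ \Big|\vartheta(x,g)-\frac{i+u}{2N^2}\Big|\le C_0e^{-\eta|g|}\Big\}.$$
A subpath as above visits $Y_1,\dots,Y_N$ in this order. A given $g$ belongs to some barrier with probability $\lesssim N^2e^{-\eta|g|}$. For large $N$ the barriers are disjoint, and $(g,g')\in Y_i\times Y_{i+1}$ forces $\langle g|g'\rangle\lesssim\log N$. An element $a'\in G$ is of the form $g^{-1}g'$ for at most $(1+|a'|)N^C$ pairs satisfying this last bound. For pairs in the barriers, $\max(|g|,|g'|)\ge N/2+|a'|/4$. By Lemma \ref{sphere}, the expectation of
$$\sum_i\sum_{g\in Y_i}P_\delta(g)^2+\sum_i\sum_{(g,g')\in Y_i\times Y_{i+1}}P_\delta(g,g')^2$$
is therefore at most $N^Ce^{-\eta N/2}$. We fix $u$ for which this quantity is at most $e^{-\eta N/3}$.

Now apply \eqref{cut} at $x$, at one point of each barrier, and at $y$. Bound each matrix $P|_{Y_i\times Y_{i+1}}$ by its Hilbert--Schmidt norm, and use the Harnack inequality to replace $x$ and $y$ by $1$. After summing over $x,y\in B(1,2N)$, the weight is at most $e^{CN-\eta N^2/6}P(a)P(b)$. Summing over $N\ge n$ proves the first assertion.

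The remaining arcs have weight $\lesssim_nP(a)P(b)$ by \eqref{cut}. This gives the upper bound in \eqref{mult}, and Lemma \ref{super} gives the lower bound. \fin

\begin{lemma}\label{div}
$I(s)\to\infty$ as $s\to\delta$.
\end{lemma}

\textbf{Proof.} Otherwise $\sum S_k<\infty$ at $s=\delta$. By \eqref{mult} we have $S_{k+l}\lesssim S_kS_l$, so $S_k$ decays exponentially. Hyperbolic groups have the rapid decay property \cite{Ha}: for some $q$, convolution by $f$ has norm $\lesssim\|(1+|g|)^qf\|_2$ on $\ell^2(G)$. Thus $P_\delta$ is a bounded operator. Summing \eqref{cut} over $g_1,\dots,g_p$ gives $\Sigma_p(\delta)/p!\le C^{p+1}$ for all $p$. The Poincar\'e series of $\Gamma$ then converges for some $s<\delta$, which is absurd. \fin

\subsection{Three limits at the boundary.}
In this subsection every limit is taken with $s\to\delta$ as well. A random element of a coset $g$ is drawn with probabilities $e^{-s|\gamma|}/P_s(g)$.

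\begin{proposition}\label{martin}
There is a continuous family $(\mu_\xi)_{\xi\in\partial G}$ of conformal probability measures such that the law of $\gamma_+$, for a random $\gamma\in g$, tends to $\mu_\xi$ as $g\to\xi$. If moreover $g^{-1}\to\xi'$, the law of $(\gamma_+,\gamma_-)$ tends to $\mu_\xi\otimes\mu_{\xi'}$.
\end{proposition}

\textbf{Proof.} Let $(y_j)$ be a geodesic ray from $1$ to $\xi$. Call a conformal measure $\mu$ \emph{directed} if
$$\lim_{n\to\infty}\ \sup_j\ \mu\{\zeta:\text{the trace of }\zeta\text{ avoids }B(y_j,n)\}=0.$$

Let $\mu$ be a limit of the laws of $\gamma_+$ as $g\to\xi$. It is conformal by \eqref{align}; let us check that it is directed. Fix $j$ and $n$. For $g$ close to $\xi$, the point $y_j$ is uniformly close to $[1,g]$. By Proposition \ref{ancona}, the trace of $\gamma$ avoids $B(y_j,n)$ with probability $O(\ep_n)$. By \eqref{cut}, it visits this ball after time $T$ with probability
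$$\lesssim_{j,n}\sum_{\pi(\alpha)\in B(y_j,n),\ |\alpha|\ge T-2D}e^{-\delta|\alpha|},$$
which tends to $0$ as $T\to\infty$. The closure of the set of directions whose trace visits $B(y_j,n)$ before time $T$ consists of directions whose trace visits $B(y_j,n+1)$. So the latter have $\mu$-measure $1-O(\ep_n)$.

Next, a directed measure $\mu$ is $\Gamma$-ergodic. If not, let $\mu'$ and $\mu''$ be its non-zero restrictions to an invariant set $E$ and to its complement. The function $F(g)=\log(\|g^{-1}\mu'\|/\|g^{-1}\mu''\|)$ is Lipschitz on $G$. If $\zeta\in Q\in\QQ_k$, Lemma \ref{shadow} gives
$$F\big(\pi(\zeta(k\tau))\big)=\log\big(\mu'(Q)/\mu''(Q)\big)+O(1).$$
By martingale convergence, $F\to+\infty$ along the trace of almost every $\zeta\in E$, and uniformly so on a subset of positive measure. Fix $n$ large. For every $j$, this subset contains a direction whose trace visits $B(y_j,n)$, necessarily at a time at least $j-n$. Hence $F(y_j)\to+\infty$. The complement of $E$ gives $F(y_j)\to-\infty$, a contradiction.

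The sum of two directed measures is directed, hence ergodic. The density of either with respect to the sum is $\Gamma$-invariant, so the two measures are proportional. This proves convergence to a limit $\mu_\xi$, and continuity in $\xi$ follows by a diagonal argument.

Finally, weight the law of $\gamma_+$ by $\psi(\gamma_-)$, where $0\le\psi\le1$ is continuous. By \eqref{align}, every limit is fixed by $\Gamma$. It is dominated by $\mu_\xi$, so it is a multiple of $\mu_\xi$. Its mass is $\mu_{\xi'}(\psi)$, by the first assertion applied to $g^{-1}$. \fin

Since $|\alpha\gamma|=|\gamma|+c(\alpha,\gamma o)$, we deduce that for each $a\in G$
\begin{equation}\label{kernel}
P(ag)/P(g)\longrightarrow\|a\mu_\xi\|\qquad\text{as }g\to\xi.
\end{equation}

\begin{proposition}\label{naim}
If $a\to\xi$ and $b\to\xi'\ne\xi$, then $\Theta_s(a,b):=P(a,b)/(P(a)P(b))$ converges to a number $\Theta(\xi,\xi')\in(0,\infty)$, which depends continuously on $(\xi,\xi')$.
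\end{proposition}

\textbf{Proof.} In view of \eqref{mult}, only convergence has to be proved. Fix $n$ large and then $T$ large. Choose a lift $\alpha$ of each element of $B(1,n)$, let $\chi_n$ be the sum of the functions $\chi\circ\alpha^{-1}$, and let $\bar\chi_n=\sum_{\omega\in\Gamma}\chi_n\circ\omega\le1$. For a geodesic $t\mapsto x_t$ with endpoints $x,y\in\oX$, put
$$J(x,y)=\int\frac{\chi_n(x_t)}{\max\big(1,\int_{t-T}^{t+T}\bar\chi_n(x_{t'})\,dt'\big)}\,dt.$$
An arc $\gamma$ from $a$ to $b$ corresponds to the $\Gamma$-orbit of pairs $(\alpha,\beta)\in a\times b$ with $\alpha^{-1}\beta=\gamma$. Let $\bar J(\gamma)$ be the sum of $J(\alpha o,\beta o)$ over this orbit; it is given by the same integral with $\bar\chi_n$ in the numerator. By Proposition \ref{martin},
\begin{equation}\label{flux}
\frac1{P(a)P(b)}\sum_\gamma e^{-s|\gamma|}\bar J(\gamma)\longrightarrow\iint e^{2\delta(\zeta|\zeta')}J(\zeta,\zeta')\,d\mu_\xi(\zeta)\,d\mu_{\xi'}(\zeta').
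\end{equation}

Let $Z$ be the number of visits of the trace to $B(1,2n)$. Call the arc \emph{slow} if two of these visits are more than $T-2$ apart. We always have $\bar J\le Z$. If the arc is not slow, then $\bar J=\min(1,\int\bar\chi_n)$, and this equals $1$ when the trace meets $B(1,n/2)$. The arcs which miss that ball have weight at most $\ep_{\lfloor n/2\rfloor}P(a)P(b)$.

By \eqref{cut} and \eqref{conv}, we have $\sum e^{-s|\gamma|}Z^2\lesssim_nP(a)P(b)$, and the slow arcs have weight $o(1)P(a)P(b)$ as $T\to\infty$, uniformly in $a,b,s$. By the Cauchy--Schwarz inequality, the left side of \eqref{flux} is therefore as close to $\Theta_s(a,b)$ as we wish, for suitable $n$ and $T$. So the upper and lower limits of $\Theta_s(a,b)$ agree. \fin

For $s>\delta$, let $\nu_s$ be the probability measure $P_s(g)^2/I(s)$ on $G$.

\begin{proposition}\label{measure}
There is a probability measure $\nu$ of full support on $\partial G$ such that the law of $(g,g^{-1})$ under $\nu_s$ tends to $\nu\otimes\nu$.
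\end{proposition}

\textbf{Proof.} Let $\psi\ge0$ be continuous on $G\cup\partial G$, and let $\nu'$ be a limit of the measures $\psi(g^{-1})\nu_s(g)$. It is carried by $\partial G$, by Lemma \ref{div}. For fixed $a$ we have $\psi(g^{-1}a^{-1})-\psi(g^{-1})\to0$ as $g\to\infty$. So \eqref{kernel} gives
\begin{equation}\label{square}
\int f\,d\nu'=\int f(a\xi)\,\|a\mu_\xi\|^2\,d\nu'(\xi)\qquad(a\in G).
\end{equation}
We show that this equation has only one probability solution.

Fix $R$ large and let $O_g=\{\xi:\langle g^{-1}|\xi\rangle\le R\}$. This set contains one of two fixed non-empty open subsets of $\partial G$. By minimality and \eqref{square}, a probability solution $\nu'$ has full support and satisfies $\nu'(O_g)\gtrsim1$. By \eqref{mult} and \eqref{kernel}, $\|g\mu_\xi\|\asymp P_\delta(g)$ on $O_g$. Hence
$$\nu'(gO_g)\asymp P_\delta(g)^2.$$
The shadows $gO_g$ with $|g|=k$ cover $\partial G$ with bounded multiplicity, and their diameters tend to $0$ as $k\to\infty$. So any two probability solutions are bounded by a constant multiple of each other. If they were distinct, the positive and negative parts of their difference would be non-zero, mutually singular solutions, which is impossible.

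Let $\nu$ be the unique solution. Taking $\psi=1$ gives $\nu_s\to\nu$. For general $\psi$ the limit is $\nu(\psi)\,\nu$, because $\nu_s$ is symmetric. \fin

\section{Proof of Theorem \ref{main}}\label{sec6}

Let $\mm=\int\mu_\xi\otimes\mu_\xi\,d\nu(\xi)$ and $w=\mm(W)$. We have $w>0$, since conformal measures have full support. For $\Phi$ continuous on $\partial X^2$, set
$$\Sigma_2(s,\Phi)=\sum_{\gamma\in\Gamma}|\gamma|^2e^{-s|\gamma|}\Phi(\gamma_+,\gamma_-).$$

\begin{proposition}\label{ode}
There is $\Upsilon\in(0,\infty)$ such that, as $s\to\delta$,
$$\Sigma_1(s)/I(s)\to w,\qquad\Sigma_2(s,\Phi)/I(s)^3\to2\Upsilon w^2\,\mm(\Phi).$$
\end{proposition}

We postpone its proof to the end of the section.

\subsection{Orbit points and closed geodesics.}\

\textbf{Proof of Theorem \ref{main}.} We have $\Sigma_1'=-\Sigma_2$, so Proposition \ref{ode} gives $(\Sigma_1^{-2})'\to4\Upsilon/w$. By Lemma \ref{div}, $\Sigma_1^{-2}\to0$. Hence $\Sigma_1$ and $I$ are asymptotic to positive multiples of $(s-\delta)^{-1/2}$, and for some $c_1>0$
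$$(s-\delta)^{3/2}\,\Sigma_2(s,\Phi)\longrightarrow c_1\mm(\Phi).$$

Take $\Phi=\phi\otimes\phi$ with $\phi>0$, and let $f$ be given by Theorem \ref{weighted}. An integration by parts gives
$$\Sigma_2(s,\Phi)\sim\delta\int_0^\infty\rho^2f(\rho)e^{-(s-\delta)\rho}\,d\rho.$$
By Karamata's Tauberian theorem, $\int_0^T\rho^2f(\rho)\,d\rho\sim\frac23c_0\mm(\Phi)T^{3/2}$, where $c_0>0$ does not depend on $\phi$. Since $f$ is non-increasing, $f(T)$ lies between its averages for $\rho^2d\rho$ over $[T,\lambda T]$ and over $[T/\lambda,T]$. Letting $T\to\infty$ and then $\lambda\downarrow1$, we get
$$f(T)\sim c_0\,\mm(\Phi)\,T^{-3/2}.$$

This is the equidistribution statement for the test function $\phi\otimes\phi$. These functions span a dense subspace of the symmetric continuous functions. All the measures involved are symmetric, the counting measures because of the map $\gamma\mapsto\gamma^{-1}$. Equidistribution follows.

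Let now $\Phi$ and $\Psi$ be continuous on $\partial X^2$. Using a partition of unity on whose pieces $\Psi$ is almost constant, we deduce
\begin{equation}\label{shift}
\rho^{3/2}e^{-\delta\rho}\sum_{\gamma\in\Gamma,\ |\gamma|+\Psi(\gamma_+,\gamma_-)\le\rho}\Phi(\gamma_+,\gamma_-)\longrightarrow c_0\,\mm(\Phi e^{-\delta\Psi}).
\end{equation}
This remains true if the values of $\Phi$ and $\Psi$ are changed by $o(1)$ as $|\gamma|\to\infty$. Since $d(x,\gamma y)=|\gamma|+\BB_{\gamma_+}(x)+\BB_{\gamma_-}(y)+o(1)$, we obtain the asymptotic of $N_\Gamma(x,y,\rho)$, with
$$C(x,y)=c_0\int_{\partial G}h_\xi(x)h_\xi(y)\,d\nu(\xi),\qquad h_\xi(x)=\int e^{-\delta\BB_\zeta(x)}\,d\mu_\xi(\zeta).$$
\fin

\textbf{Proof of Corollary \ref{closed}.} We argue as in \cite[Chapter 5]{Ro1}. Sum the integral of $\chi$ along the axis of $\gamma$ over all $\gamma\in\Gamma\setminus\{1\}$ with $\ell(\gamma)\le L$. Each conjugacy class of $\Gamma_0$ contained in $\Gamma$ contributes the length of its underlying primitive geodesic.

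For large $|\gamma|$, the axis stays at bounded distance from $o$ if and only if $(\gamma_+|\gamma_-)$ stays bounded. In that case its endpoints are close to $\gamma_\pm$, and $\ell(\gamma)=|\gamma|-2(\gamma_+|\gamma_-)+o(1)$. By \eqref{shift}, the sum is asymptotic to $c_0w\,e^{\delta L}L^{-3/2}$.

Let $\delta_0$ be the critical exponent of $\Gamma_0$, so that $N_{\Gamma_0}(o,o,t)\asymp e^{\delta_0t}$. Proper powers contribute $O(Le^{\delta_0L/2})$. Conjugating a fixed non-trivial element of $\Gamma$ by the elements of length at most $t$ shows that $N_\Gamma(o,o,2t+O(1))\gtrsim e^{\delta_0t}/t$. By Theorem \ref{main} this forces $\delta>\delta_0/2$, so proper powers are negligible. A partial summation gives the corollary, with $C=c_0w$. \fin

\subsection{The two derivatives.}\

\textbf{Proof of Proposition \ref{ode}.} Writing $|\gamma|=\sum_\alpha\int_0^{|\gamma|}\chi(\alpha\gamma_+(t))\,dt$, we get
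$$\Sigma_1(s)=\sum_g\sum_{\alpha,\beta\in g}e^{-s|\alpha|-s|\beta|}\,e^{2s(\alpha o|\beta o)}\int_{[\alpha o,\beta o]}\chi.$$
The inner sum divided by $P(g)^2$ is bounded, and tends to $\mu_\xi\otimes\mu_\xi(W)$ as $g\to\xi$ and $s\to\delta$. The first limit then follows from Proposition \ref{measure}.

For the second limit we mark two points on the loop:
$$|\gamma|^2=2\sum_{\alpha\beta\omega=\gamma}\ \iint_{0\le t<t'\le|\gamma|}\chi\big(\alpha^{-1}\gamma_+(t)\big)\,\chi\big((\alpha\beta)^{-1}\gamma_+(t')\big)\,dt\,dt'.$$
Thus $\Sigma_2(s,\Phi)=2\sum e^{-s(|\alpha|+|\beta|+|\omega|)}Y(\alpha,\beta,\omega)$, where the sum is over $\alpha\beta\omega\in\Gamma$ and the function $Y$ is bounded. When the three lengths tend to infinity and $s\to\delta$,
\begin{equation}\label{three}
Y(\alpha,\beta,\omega)=\Phi(\alpha_+,\omega_-)\,W(\alpha_-,\beta_+)\,W(\beta_-,\omega_+)+o(1).
\end{equation}
Indeed $Y$ and the product both vanish unless $(\alpha^{-1}o|\beta o)$ and $(\beta^{-1}o|\omega o)$ are bounded, and in that case \eqref{align} applies at both joints.

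The cosets of $\alpha,\beta,\omega$ can be written $a_1^{-1}a_2$, $a_2^{-1}a_3$, $a_3^{-1}a_1$, where the triple $(a_1,a_2,a_3)\in G^3$ is unique up to left translation. We translate it so that its centre is near $1$. To do so continuously, choose a continuous function $\Xi_0\ge0$ on $(G\cup\partial G)^3$ which equals $1$ on the triples of $G^3$ with $\max_{i\ne j}\langle a_i|a_j\rangle\le R$ and vanishes on those where this maximum is at least $2R$. For large $R$ these two sets have disjoint closures, every triple of $G^3$ has a translate in the first set, and $\Xi_0$ does not vanish identically on $(\partial G)^3$. Only finitely many translates of the support of $\Xi_0$ meet this support. So $\Xi=\Xi_0/\sum_g\Xi_0\circ g$, extended by $0$, is continuous, and its translates add up to $1$ on $G^3$. It follows that
$$\frac{\Sigma_2(s,\Phi)}{2I(s)^3}=\int\Xi\cdot\Theta_s(a_1,a_2)\,\Theta_s(a_2,a_3)\,\Theta_s(a_3,a_1)\cdot\bar Y\ d\nu_s^{\otimes3}(a_1,a_2,a_3),$$
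where $\bar Y$ is the mean of $Y$ for independent random elements $\alpha,\beta,\omega$ of the three cosets. The integrand is bounded, by \eqref{mult}.

Suppose that $s\to\delta$, $a_i\to\xi_i$ and $a_i^{-1}\to\xi_i'$, with the triple staying in the support of $\Xi$. The points $\xi_i$ are distinct, so Proposition \ref{naim} applies to the three factors $\Theta_s$. For $j\ne i$ we have $\langle a_i^{-1}|a_i^{-1}a_j\rangle=|a_i|-\langle a_i|a_j\rangle\to\infty$, and hence $a_i^{-1}a_j\to\xi_i'$. By Proposition \ref{martin} and \eqref{three},
$$\bar Y\longrightarrow\mu_{\xi_1'}^{\otimes2}(\Phi)\ \mu_{\xi_2'}^{\otimes2}(W)\ \mu_{\xi_3'}^{\otimes2}(W).$$
By Proposition \ref{measure}, the six points $\xi_i,\xi_i'$ are independent in the limit, each with law $\nu$. The integral therefore tends to $\Upsilon\,\mm(\Phi)\,w^2$, where
$$\Upsilon=\int_{(\partial G)^3}\Xi\cdot\Theta(\xi_1,\xi_2)\,\Theta(\xi_2,\xi_3)\,\Theta(\xi_3,\xi_1)\ d\nu^{\otimes3}.$$
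This number is finite, and it is positive because $\nu$ has full support. \fin

\end{document}
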